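\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\I}{{\bf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BX}{{\mathbb X}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dint}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oP}{\overline{\Phi}}
\DeclareMathOperator{\BC}{Cov}
\DeclareMathOperator{\BV}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\MST}{MST}

\begin{document}
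\title{Cram\'er's theorem on Poisson spaces:\\ weighted second order Poincar\'e inequalities\\ and minimal spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a second order Poincar\'e inequality that controls the \emph{relative} error in the normal approximation of a Poisson functional, down to exponentially small probabilities. It is linear in the second order difference operator and requires only a first moment bound, which must persist when the probability measure is reweighted by a slowly varying function of the functional. Our main application is the length of the Euclidean minimal spanning tree of a Poisson process of intensity $t$, in any dimension $d\ge2$. We show that the logarithm of the ratio between its standardized tail and the Gaussian tail at $x$ is $O((1+x^3)/\sqrt t)$ throughout the range $0\le x\le c\sqrt t$. We also obtain exact tail asymptotics for $x=o(t^{1/4})$, a local limit theorem, and a coupling with a Gaussian variable whose error is of the order of one edge length. For the minimal spanning tree of a bounded degree graph with $m$ uniformly weighted edges, we prove Cram\'er's formula with the exact rate function and relative error $O((1+x)/\sqrt m)$ for all $x\le c\sqrt m$. The proofs use no estimate from critical percolation.
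\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and motivation}

Let $\eta$ be a Poisson process on a measurable space $\BX$ with $\sigma$-finite intensity measure $\lambda$. Given $F=f(\eta)$, put $D_xF:=f(\eta+\delta_x)-f(\eta)$ and $D^2_{x,y}F:=D_yD_xF$. The second order Poincar\'e inequalities of Last, Peccati and Schulte \cite{LPS} bound the distance between $F$ and a Gaussian variable by integrals of moments of $DF$ and $D^2F$. They show that many geometric functionals are as close to Gaussian, in the Kolmogorov distance, as a sum of independent variables with the same variance.

Much more is true for independent summands. Let $X$ be a standardized sum of $n$ i.i.d.\ variables with an exponential moment, and let $\oP=1-\Phi$ be the standard Gaussian tail. Cram\'er's theorem (see \cite[Chapter VIII]{Pe}) implies that
\begin{equation}\label{e:cramer}
\bigg|\log\frac{\BP(X>x)}{\oP(x)}\bigg|\le C\,\frac{1+x^3}{\sqrt n},\qquad 0\le x\le c\sqrt n .
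\end{equation}
This one estimate contains the Berry--Esseen bound, the equivalence of the two tails for $x=o(n^{1/6})$, and the moderate deviation principle on all scales. It remains informative for events of probability $e^{-cn}$, about which a bound on the Kolmogorov distance says nothing.

The aim of this paper is to derive \eqref{e:cramer} from an inequality involving $DF$ and $D^2F$, and to do so for the \emph{minimal spanning tree} (MST). The MST is the example from which the theory of stabilization grew \cite{KL}, and it is also the standard example to which the quantitative part of that theory does not apply. Its length is an integral, over $r$, of the number of clusters in continuum percolation with connection radius $r$. The integral runs through the critical radius, so one cannot expect exponential stabilization.

Two observations allow us to avoid this obstacle. First, \eqref{e:cramer} follows from a bound on the \emph{first} moment of $\iint|D^2_{x,y}F|\,\lambda(\dint x)\lambda(\dint y)$, provided the bound also holds under measures whose density is a slowly varying function of $F$. No concentration estimate for a Stein kernel is needed, and no higher cumulant. Second, for the MST this first moment can be bounded by counting. The integral $\int|D^2_{x,y}F|\,\lambda(\dint x)$ is controlled by the volume of the locations $x$ that join two clusters near $y$, integrated over $r$. By an isoperimetric argument, this volume can be exchanged for the number of tree edges that disappear when $y$ is inserted. That number is bounded deterministically, so the argument survives a change of measure.

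\subsection{Main results}

For $A>0$ let $\cW_A$ be the class of \emph{weights} $w:\R\to(0,\infty)$ satisfying
$$
w(u)\le w(v)\,e^{|u-v|/A},\qquad u,v\in\R .
$$
Let $P_s$, $s\in[0,1]$, be the operators in Mehler's formula: $P_s$ keeps each point of $\eta$ with probability $s$, adds an independent Poisson process with intensity measure $(1-s)\lambda$, and averages. Define
$$
\Gamma_A:=\int |D_yF|\,e^{|D_yF|/A}\bigg(|D_yF|+\int_0^1\!\!\int P_s|D^2_{x,y}F|\,\lambda(\dint x)\,\dint s\bigg)\lambda(\dint y).
$$
We assume that the add-one cost is bounded after averaging. That is, there is a measurable function $b$ such that, for all $x\in\BX$, all configurations $\mu$ and all $s\in[0,1)$,
\begin{equation}\label{e:b}
|\BE D_xf(\mu+\zeta)|\le b(s),\qquad \gamma:=\int_0^1b(s)\,\dint s<\infty,
\end{equation}
where $\zeta$ is a Poisson process with intensity measure $(1-s)\lambda$. Throughout, $N$ is a standard Gaussian variable.

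\begin{theorem}\label{t:general}
There are absolute constants $c,C>0$ with the following property. Let $F=f(\eta)$ have finite exponential moments of all orders and variance $\sigma^2>0$. Assume \eqref{e:b} and $\BE\int(D_xF)^2\lambda(\dint x)<\infty$. Suppose that, for some $A>0$,
\begin{equation}\label{e:H}
2\gamma\,\BE[w(F)\Gamma_A]\le A\sigma^2\,\BE w(F),\qquad w\in\cW_A,
\end{equation}
and that $\eps:=A/\sigma\le c$. Then $X:=(F-\BE F)/\sigma$ satisfies
\begin{align}
\bigg|\log\frac{\BP(X>x)}{\oP(x)}\bigg|&\le C\eps(1+x^3), && 0\le x\le c/\eps,\label{e:g1}\\
\bigg|\log\frac{\BP(X>x)}{\oP(x)\,\BE e^{xX-x^2/2}}\bigg|&\le C\eps(1+x^2), && 0\le x\le c/\sqrt\eps,\label{e:g2}\\
\bigg|\log\frac{\BP(x<X\le x+h)}{\BP(x<N\le x+h)}\bigg|&\le C\eps\Big(\frac1h+|x|^3\Big), && |x|\le c/\eps,\quad C\eps\le h\le\frac1{1+|x|}.\label{e:g3}
\end{align}
The same estimates hold for $-X$.
\end{theorem}

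A Poisson variable with parameter $n$ satisfies the assumptions with $A=3$. Hence the order of the error in \eqref{e:g1} cannot be improved in general.

\begin{corollary}\label{c:coupling}
Under the assumptions of Theorem \ref{t:general}, and with other absolute constants, $\sup_x|\BP(X\le x)-\Phi(x)|\le C\eps$. Moreover, $F$ and $N$ can be defined on one probability space so that
$$
|F-\BE F-\sigma N|\le CA(1+N^2)\quad\text{whenever } |N|\le c/\eps .
$$
\end{corollary}

We turn to the main application. Let $d\ge2$, let $H\subset\R^d$ be compact and convex with interior points, and let $\rho:H\to[a,1/a]$ be measurable, where $0<a\le1$. Let $\eta_t$ be a Poisson process on $H$ with intensity $t\rho$. Let $\psi:[0,\infty)\to\R$ be a Lipschitz function with $\psi(0)=0$ that does not vanish identically, and put
$$
L_t:=\sum_{e\in\MST(\eta_t)}\psi\big(t^{1/d}|e|\big).
$$
For $\psi(r)=r$ this is the length of the MST, in units of the typical edge length.

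\begin{theorem}\label{t:euclid}
There are $c,C,t_0>0$, depending only on $d$, $H$, $a$ and $\psi$, such that the following holds for $t\ge t_0$. We have $ct\le\BV L_t\le Ct$, and $L_t$ satisfies the assumptions of Theorem \ref{t:general} with $A=C$. In particular,
$$
\bigg|\log\frac{\BP\big(\pm(L_t-\BE L_t)>x\sqrt{\BV L_t}\big)}{\oP(x)}\bigg|\le C\,\frac{1+x^3}{\sqrt t},\qquad 0\le x\le c\sqrt t,
$$
and \eqref{e:g2}, \eqref{e:g3} and Corollary \ref{c:coupling} hold with $\eps$ of order $t^{-1/2}$.
\end{theorem}

Thus the length of a tree with about $t$ edges can be coupled with a Gaussian variable up to the length of a few edges. Estimate \eqref{e:g2} determines the tail up to a factor $1+o(1)$ for $x=o(t^{1/4})$, which extends beyond the zone where \eqref{e:g1} guarantees a Gaussian tail.

When the edge weights are independent, the argument can be run under the exponentially tilted measure itself. This gives exact asymptotics for all $x=o(\sqrt m)$.

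\begin{theorem}\label{t:graph}
For every $D\ge2$ there are $c,C,m_0>0$ with the following property. Consider a connected graph with $m\ge m_0$ edges and degrees at most $D$, whose edges have independent weights, uniform on $[0,1]$. Let $F$ be the weight of its MST, let $\sigma^2:=\BV F$, and put
$$
\Lambda(\theta):=\log\BE e^{\theta(F-\BE F)},\qquad \Lambda^*(u):=\sup_{\theta\in\R}\,(\theta u-\Lambda(\theta)).
$$
Then $cm\le\sigma^2\le Cm$ and, for $0<x\le c\sqrt m$,
$$
\frac{\BP\big(\pm(F-\BE F)>x\sigma\big)}{\oP(x)}=\exp\Big(\frac{x^2}2-\Lambda^*(\pm x\sigma)\Big)(1+\vartheta),\qquad|\vartheta|\le C\,\frac{1+x}{\sqrt m}.
$$
Moreover, $|x^2/2-\Lambda^*(\pm x\sigma)|\le Cx^3/\sqrt m$.
\end{theorem}

This is Cram\'er's formula with its classical error term. It applies to boxes in ${\mathbb Z}^d$ for every $d$, but it needs neither transitivity nor amenability.

\subsection{Further connections with the existing literature}

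\noindent(a) {\it Minimal spanning trees}. The central limit theorem is due to Kesten and Lee \cite{KL} and, in the plane, to Alexander \cite{Al}. The first rates were found by Chatterjee and Sen \cite{CS}: in the Euclidean model, a small power of $t$ for $d=2$ and a power of $\log t$ for $d\ge3$. Their method rests on two-arm estimates. It was extended in \cite{LPY}, where the MST is given as an example that is out of reach of second order Poincar\'e inequalities. Large deviation principles for Euclidean functionals were proved by Sepp\"al\"ainen and Yukich \cite{SY}; they describe probabilities up to a factor $e^{o(t)}$. We are not aware of an earlier estimate of the relative error in the tail of the MST length.

\medskip
\noindent(b) {\it Second order inequalities}. These originate in \cite{Ch}. The Poisson version \cite{LPS} has been refined in \cite{LSY,TY}, among others. These works bound absolute errors, through integrals of fractional powers of moments of $D^2F$. Cram\'er-type results for Poisson functionals have been obtained by the method of cumulants, for exponentially stabilizing functionals \cite{ERS} and for multiple integrals and $U$-statistics \cite{ST}. We apply a covariance identity twice, as in the Gaussian argument of \cite{NP}, and keep the weight $w(F)$ inside the expectation.

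\medskip
\noindent(c) {\it Origin of the tools}. Relative errors have been derived from Stein identities in \cite{CFS,LLL} and from Wasserstein bounds in \cite{FK}; see \cite{Ji} for weakly dependent sequences. Our version uses the zero-bias density of \cite{GR}. The passage from tail estimates to a quantile coupling is classical \cite{MZ}. The expression of the MST length through cluster counts appears in \cite{AB}, and comparing two kinds of pivotality by a local modification is an idea of \cite{AG}. The proof of Theorem \ref{t:graph} uses Cram\'er's change of measure and a quadratic inequality that resembles the evolution of the Hessian under the Polchinski flow \cite{BBD}.

\medskip
\noindent(d) {\it What is not proved}. For the Euclidean MST we obtain exact asymptotics only for $x=o(t^{1/4})$. We do not treat binomial input or non-Lipschitz edge weights. We also do not show that the third cumulant of the MST length is of order $t$, so we do not claim a matching lower bound on the error for this particular functional.

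\subsection{Plan}

Section \ref{s:prel} fixes notation. Section \ref{s:stein} derives tail estimates from weighted Stein inequalities, and Section \ref{s:proof} proves Theorem \ref{t:general} and Corollary \ref{c:coupling}. Theorems \ref{t:euclid} and \ref{t:graph} are proved in Sections \ref{s:euclid} and \ref{s:graph}.

\section{Preliminaries}\label{s:prel}

We use the Mecke formula $\BE\int g(x,\eta)\,\eta(\dint x)=\BE\int g(x,\eta+\delta_x)\,\lambda(\dint x)$, valid for measurable $g\ge0$, and the Poincar\'e inequality $\BV F\le\BE\int(D_xF)^2\lambda(\dint x)$; see \cite{LP}.

Given $s\in[0,1]$, let $\alpha,\zeta,\zeta'$ be independent Poisson processes with intensity measures $s\lambda$, $(1-s)\lambda$ and $(1-s)\lambda$, and put
\begin{equation}\label{e:pair}
\eta=\alpha+\zeta,\qquad\eta'=\alpha+\zeta' .
\end{equation}
Then $P_sg(\eta)=\BE[g(\eta')\mid\eta]$, and the pair $(\eta,\eta')$ is exchangeable.

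Attaching independent uniform times to the points of $\eta$ gives a Poisson process $\xi$ on $\BX\times[0,1]$. Let $\xi_s$ be its restriction to $\BX\times[0,s)$. By \cite[Theorem 1.5]{LP}, all square-integrable functionals $U,V$ of $\xi$ satisfy
\begin{equation}\label{e:cov}
\BC(U,V)=\BE\int_0^1\!\!\int\BE[D_{(x,s)}U\mid\xi_s]\;\BE[D_{(x,s)}V\mid\xi_s]\,\lambda(\dint x)\,\dint s .
\end{equation}
If $U,V\ge0$ depend only on $\eta$, then $\BE\big[\BE[U\mid\xi_s]\,\BE[V\mid\xi_s]\big]=\BE[U\,P_sV]$.

The class $\cW_A$ is closed under translations and positive linear combinations, and it shrinks as $A$ grows. Let $S(v):=(1+e^{-v})^{-1}$ and $\beta_{u,h}(v):=h^{-1}S'((v-u)/h)$. Then $\beta_{u,h}\in\cW_h$, and
\begin{equation}\label{e:S}
|S''|\le S',\qquad \tfrac14e^{-|v|}\le S'(v),\qquad|S(v)-\I\{v>0\}|\le 2S'(v).
\end{equation}
The letters $c,C$ denote positive constants that may change from line to line. In Sections \ref{s:stein} and \ref{s:proof} these constants, and those in $O(\cdot)$, are absolute.

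\section{Weighted Stein inequalities}\label{s:stein}

In this section all random variables have finite exponential moments of all orders, and all test functions $\varphi$ are twice continuously differentiable.

\begin{lemma}\label{l:zero}
Let $\BE X=0$, $\BE X^2=1$ and $0<\eps\le c$. Suppose that
\begin{equation}\label{e:stein}
|\BE[X\varphi(X)]-\BE\varphi'(X)|\le\eps\,\BE w(X)\quad\text{whenever }|\varphi''|\le w\in\cW_\eps .
\end{equation}
Then \eqref{e:g1} and \eqref{e:g3} hold.
\end{lemma}

\begin{proof}
The function $p(u):=\BE[X\I\{X>u\}]$ is a probability density, the zero-bias density of $X$. Put
$$
T(u):=\int_u^\infty p(v)\,\dint v=\BE[X(X-u)_+],\qquad \cE(u):=\BP(X>u)-T(u).
$$

{\it Step 1: a local bound.} Let $h\ge2\eps$, $|u|\le1/(8h)$, $\beta:=\beta_{u,h}$ and $\varphi(v):=S((v-u)/h)$. Then $\varphi'=\beta$ and $|\varphi''|\le\beta/h$, so \eqref{e:stein} gives $\BE\beta(X)\le2\BE[X\varphi(X)]$. Since $(v-u)(\varphi(v)-\I\{v>u\})\le0$, \eqref{e:S} yields
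$$
v\big(\varphi(v)-\I\{v>u\}\big)\le2h|u|\beta(v)\le\beta(v)/4 .
$$
Therefore
\begin{equation}\label{e:local}
\BE\beta(X)\le4p(u),\qquad\BE e^{-|X-u|/h}\le16h\,p(u).
\end{equation}
In particular $p(u)>0$.

{\it Step 2: comparison with the zero-bias law.} Let $h=2\eps$, $|u|\le1/(32\eps)$ and $\varphi(v):=h\log(1+e^{(v-u)/h})$, so that $\varphi''=\beta_{u,h}$. By \eqref{e:S} and \eqref{e:local}, $\BE\varphi'(X)=\BP(X>u)+O(\eps p(u))$. Also $0\le\varphi(v)-(v-u)_+\le he^{-|v-u|/h}$, whence
$$
|v|\,\big|\varphi(v)-(v-u)_+\big|\le h|u|e^{-|v-u|/h}+h^2e^{-|v-u|/(2h)} .
$$
Using \eqref{e:local} with $h$ and $2h$, we get $\BE[X\varphi(X)]=T(u)+O(\eps p(u))$. Now \eqref{e:stein} gives
\begin{equation}\label{e:Z}
|\cE(u)|\le C\eps\,p(u),\qquad|u|\le1/(32\eps).
\end{equation}

{\it Step 3: a differential equation.} The function
$$
k(u):=p(u)-u\cE(u)=uT(u)+\int_u^\infty\BP(X>v)\,\dint v
$$
is locally absolutely continuous, and $k'=-uk-(1+u^2)\cE$ almost everywhere. Let $\tau:=c_1/\eps$ with $c_1$ small. On $[-\tau,\tau]$, \eqref{e:Z} gives $k=p\,e^{O(\eps|u|)}$ and $(\log k)'=-u+O(\eps(1+u^2))$. Hence
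\begin{equation}\label{e:p}
p(u)=k(0)\exp\big(-u^2/2+O(\eps(1+|u|^3))\big),\qquad|u|\le\tau,
\end{equation}
and the error in the exponent is at most $1+u^2/4$ if $c_1$ is small enough. It also follows that
\begin{equation}\label{e:harnack}
c\,p(u)\le p(v)\le Cp(u)\qquad\text{if }|u|\le\tau/2\text{ and }|v-u|\le(1+|u|)^{-1}.
\end{equation}
Since $\BP(X>\tau)\le p(\tau)/\tau$, \eqref{e:Z} gives $T(\tau)\le C\eps p(\tau)$. In the same way $1-T(-\tau)\le C\eps p(-\tau)$. As $p$ integrates to one, \eqref{e:p} now shows that $k(0)=(2\pi)^{-1/2}e^{O(\eps)}$.

{\it Step 4: conclusion.} Let $0\le x\le\tau/2$. Given $N>x$, the variable $V:=N-x$ is stochastically smaller than $|N|$, and $N^3\le4x^3+4V^3$. For $c_1$ small we have $\BE[e^{\pm C\eps V^3}\I\{V\le\tau-x\}\mid N>x]=1+O(\eps)$. Moreover $T(\tau)\le C\eps e^{-\tau^2/4}\le C\eps\oP(x)$. Integrating \eqref{e:p} thus gives
$$
T(x)=\oP(x)\exp\big(O(\eps(1+x^3))\big).
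$$
By \eqref{e:Z} and \eqref{e:harnack}, $|\cE(x)|\le C\eps(1+x)T(x)$, and \eqref{e:g1} follows for $x\le c/\eps$. For the same reasons, $\BP(x<X\le x+h)=(1+O(\eps/h))\int_x^{x+h}p(v)\,\dint v$ in the range of \eqref{e:g3}. Together with \eqref{e:p}, this proves \eqref{e:g3}.
\end{proof}

The second lemma will be applied under tilted measures.

\begin{lemma}\label{l:interval}
Let $0<\eps\le1/4$ and $0\le\delta\le1/4$. Suppose that
$$
|\BE[Y\varphi(Y)]-\BE\varphi'(Y)|\le\delta\,\BE w_1(Y)+\eps\,\BE w_2(Y)
$$
whenever $w_1,w_2\in\cW_\eps$, $|\varphi|+|\varphi'|\le w_1$ and $|\varphi''|\le w_2$. Then, for $y>0$,
$$
\BE[e^{-yY}\I\{Y>0\}]=e^{y^2/2}\,\oP(y)\,\big(1+O(\delta+\eps(1+y))\big).
$$
\end{lemma}

\begin{proof}
Taking $\varphi(v)=v$ and $w_1(v)=1+|v|$ gives $\BE Y^2\le C$. Let $h:=4\eps$ and $\beta_u:=\beta_{u,h}$. Taking $\varphi(v)=S((v-u)/h)$, $w_1=1+\beta_u$ and $w_2=\beta_u/h$ gives $\BE\beta_u(Y)\le C$ for all $u\in\R$.

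For $t>0$ let
$$
g(v):=\int_0^t\beta_u(v)\,\dint u=S(v/h)-S((v-t)/h).
$$
Then $g\in\cW_\eps$ and $\BE g(Y)\le C(t\wedge1)$. Also $|g'|\le\beta_0+\beta_t$ and $|g-\I_{(0,t]}|\le2h(\beta_0+\beta_t)$. Let $\varphi$ be the bounded solution of $\varphi'(v)-v\varphi(v)=g(v)-\BE g(N)$, that is,
$$
\varphi(v)=-e^{v^2/2}\int_v^\infty(g(u)-\BE g(N))e^{-u^2/2}\,\dint u=e^{v^2/2}\int_{-\infty}^v(g(u)-\BE g(N))e^{-u^2/2}\,\dint u .
$$
We have $(1+|v|)|\varphi(v)|\le C(t\wedge1)$. For $t\ge1$ this follows from $0\le g\le1$. For $t\le1$ it follows from $\BE g(N)\le t$ and $\int_{|u|\ge|v|}g(u)\,\dint u\le Cte^{-|v|}$. Consequently
$$
|\varphi|+|\varphi'|\le g+C(t\wedge1),\qquad|\varphi''(v)|\le\beta_0(v)+\beta_t(v)+C(1+|v|).
$$
The assumption now gives
$$
|\BP(0<Y\le t)-\BP(0<N\le t)|\le C\big(\delta(t\wedge1)+\eps\big).
$$
Integrate this against $ye^{-yt}\,\dint t$, and use that $\BE[e^{-yN}\I\{N>0\}]=e^{y^2/2}\oP(y)\ge c/(1+y)$.
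\end{proof}

\section{Proofs of Theorem \ref{t:general} and Corollary \ref{c:coupling}}\label{s:proof}

\begin{proposition}\label{p:stein}
Let $F$ satisfy the assumptions of Theorem \ref{t:general} that precede \eqref{e:H}, and let $\BE F=0$. If $|\varphi''|\le w\in\cW_A$, then
$$
|\BE[F\varphi(F)]-\sigma^2\BE\varphi'(F)|\le2\gamma\,\BE[w(F)\Gamma_A].
$$
\end{proposition}

\begin{proof}
We may assume that the right-hand side is finite. Put $g_{x,t}:=\BE[D_xF\mid\xi_t]$ and $H_{x,t}:=g_{x,t}D_xF$. By \eqref{e:b}, $|g_{x,t}|\le b(t)$, so $H_{x,t}$ is square-integrable for almost all $(x,t)$. Taylor's formula gives
$$
|D_x\varphi(F)-\varphi'(F)D_xF|\le(D_xF)^2e^{|D_xF|/A}w(F).
$$
By \eqref{e:cov}, $\BE[F\varphi(F)]=\iint\BE[g_{x,t}D_x\varphi(F)]\,\lambda(\dint x)\,\dint t$ and $\sigma^2=\iint\BE H_{x,t}\,\lambda(\dint x)\,\dint t$. Hence the quantity to be estimated is at most
\begin{equation}\label{e:split}
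\gamma\,\BE\Big[w(F)\int(D_xF)^2e^{|D_xF|/A}\lambda(\dint x)\Big]+\iint|\BC(\varphi'(F),H_{x,t})|\,\lambda(\dint x)\,\dint t .
\end{equation}
We apply \eqref{e:cov} once more. The product rule reads
$$
D_{(y,s)}H_{x,t}=g_{x,t}D^2_{x,y}F+\I\{s<t\}\,\BE[D^2_{x,y}F\mid\xi_t]\;D_xf(\eta+\delta_y).
$$
In the second summand, condition first on $\xi_t$ and use $|\BE[D_xf(\eta+\delta_y)\mid\xi_t]|\le b(t)$. This shows that
$$
\big|\BE[D_{(y,s)}H_{x,t}\mid\xi_s]\big|\le2b(t)\,\BE\big[|D^2_{x,y}F|\bigm|\xi_s\big].
$$
Since $|D_y\varphi'(F)|\le|D_yF|e^{|D_yF|/A}w(F)$, we obtain
$$
|\BC(\varphi'(F),H_{x,t})|\le2b(t)\int_0^1\!\!\int\BE\big[w(F)|D_yF|e^{|D_yF|/A}P_s|D^2_{x,y}F|\big]\lambda(\dint y)\,\dint s .
$$
Inserting this into \eqref{e:split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
The assumptions are unchanged when $F$ is translated or replaced by $-F$. After rescaling, Proposition \ref{p:stein} and \eqref{e:H} give \eqref{e:stein}. So Lemma \ref{l:zero} yields \eqref{e:g1} and \eqref{e:g3}, and also \eqref{e:g2} at $x=0$.

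Let $0<x\le c/\sqrt\eps$, let $\BP_x$ have density $e^{xX}/\BE e^{xX}$, and put $Y:=X-x$. Let $w_1,w_2\in\cW_{2\eps}$, $|\varphi|+|\varphi'|\le w_1$ and $|\varphi''|\le w_2$. The second derivative of $e^{xv}\varphi(v-x)$ is bounded by
$$
e^{xv}\big((x^2+2x)w_1(v-x)+w_2(v-x)\big),
$$
which belongs to $\cW_\eps$. By \eqref{e:stein}, $Y$ satisfies the assumption of Lemma \ref{l:interval} under $\BP_x$, with $\delta=\eps(x^2+2x)$ and with $2\eps$ in place of $\eps$. Since
$$
\BP(X>x)=e^{-x^2}\,\BE[e^{xX}]\;\BE_x[e^{-xY}\I\{Y>0\}],
$$
that lemma gives \eqref{e:g2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:coupling}]
Let $\delta(x):=K\eps(1+x^2)$, where $K$ is a large absolute constant. Decrease $c$ so that $\delta(x)\le(1+|x|)/2$ for $|x|\le c/\eps$. For $x\ge0$ we have $-(\log\oP)'\ge c'(1+x)$ on $[(x-1)/2,\infty)$, with $c'$ absolute. So \eqref{e:g1}, applied to $X$ and $-X$, implies
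$$
\Phi(x-\delta(x))\le\BP(X\le x)\le\Phi(x+\delta(x)),\qquad|x|\le c/\eps .
$$
This gives the uniform bound for $|x|\le c/\eps$, and then for all $x$ by monotonicity.

Now realize $X$ as the image of $\Phi(N)$ under its quantile function. Then $N\le x-\delta(x)$ implies $X\le x$, and $N>x+\delta(x)$ implies $X>x$. If $|N|\le c/\eps$ with a smaller $c$, we may take $x=N\pm4\delta(N)$, for which $\delta(x)\le3\delta(N)$. Thus $|X-N|\le4\delta(N)$.
\end{proof}

\section{Application to the Euclidean minimal spanning tree}\label{s:euclid}

We dilate space by $t^{1/d}$. Then $\eta$ is a Poisson process on $W:=t^{1/d}H$ whose intensity measure $\lambda$ has a density with values in $[a,1/a]$, and $L_t=F=f(\eta)$ with $f(\mu):=\sum_{e\in\MST(\mu)}\psi(|e|)$. We may assume that $|\psi'|\le1$ and $\Delta:=\diam W\ge1$. Constants now depend only on $d$, $H$, $a$ and $\psi$.

Configurations are finite subsets of $W$, and we write $\mu+z$ for $\mu\cup\{z\}$. We set $f(\emptyset):=0$ and $\dist(z,\emptyset):=\Delta$. Let $B(z,r)$ be the closed ball, $W(z,r):=W\cap B(z,r)$, and let $|\cdot|$ denote volume. By convexity, for $z\in W$ and $u\ge1$,
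\begin{equation}\label{e:vol}
|W(z,ur)|\le u^d|W(z,r)|,\qquad\text{and}\qquad|W(z,r)|\ge cr^d\ \text{ if }r\le2\Delta .
\end{equation}

\subsection{The difference operators}

An \emph{$r$-cluster} of $\mu$ is a component of the graph that joins points of $\mu$ at distance at most $r$. Let $K_r(\mu)$ be the number of $r$-clusters. If $\mu\ne\emptyset$, exactly $K_r(\mu)-1$ edges of the MST are longer than $r$. Therefore
\begin{equation}\label{e:int}
f(\mu)=\int_0^\Delta\psi'(r)(K_r(\mu)-1)\,\dint r,\qquad\mu\ne\emptyset .
\end{equation}
For $Q\subset W$ let $Q^r:=\{z\in W:\dist(z,Q)\le r\}$. Let $\cC_r(z,\mu)$ be the set of $r$-clusters $Q$ with $z\in Q^r$. Then $D_zK_r(\mu)=1-\#\cC_r(z,\mu)$, and $\#\cC_r(z,\mu)\le3^d$ by a packing argument. The degrees of an MST are also at most $3^d$, because adjacent edges form angles of at least $\pi/3$.

\begin{lemma}\label{l:addone}
{\rm(a)} $|D_zf(\mu)|\le C\dist(z,\mu)$.

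{\rm(b)} Let $k\ge1$ and $\chi\subset W(z,k)$. If $\mu$ is empty or meets $W(z,k+1)$, then
$$
|f(\mu\cup\chi)-f(\mu)|\le C(k^d+\#\chi).
$$
\end{lemma}

\begin{proof}
(a) If $\mu=\emptyset$, then $D_zf(\mu)=0$. Otherwise let $p\in\mu$ be nearest to $z$, and let $\ell$ denote the length of the MST. Replacing each edge $\{z,q\}$ of $\MST(\mu+z)$ by $\{p,q\}$ shows that $D_z\ell(\mu)\ge-3^d|z-p|$. Now $D_zK_r$ equals $1$ for $r<|z-p|$ and is nonpositive otherwise. Hence
$$
\int_0^\Delta|D_zK_r(\mu)|\,\dint r=2|z-p|-D_z\ell(\mu)\le C|z-p|,
$$
and \eqref{e:int} gives the claim.

(b) Cover $W(z,k)$ by at most $Ck^d$ unit cubes, ordered so that consecutive cubes are adjacent. Insert the points of $\chi$ in this order and apply (a) at each step.
\end{proof}

Fix $y\in W$. The following radius measures the size of the empty regions near $y$:
$$
R(\mu):=\sup\{r\in(0,\Delta]:\dist(z,\mu)\ge r/4\text{ for some }z\in W(y,r)\},\qquad\sup\emptyset:=0 .
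$$
It does not increase when points are added, and $\dist(y,\mu)\le R(\mu)$. With both sums running over ordered pairs of distinct clusters $Q,Q'\in\cC_r(y,\mu)$, put
$$
V_r(\mu):=\sum|Q^r\cap Q'^r|,\qquad U_r(\mu):=\sum\cH^{d-1}\big(\{z\in Q'^r:\dist(z,Q)=r\}\big).
$$
Here $\cH^{d-1}$ is Hausdorff measure. When all distances in $\mu+y$ are distinct, we call an edge of $\MST(\mu)$ \emph{critical} if it does not belong to $\MST(\mu+y)$.

\begin{lemma}\label{l:det}
{\rm(a)} If $R(\mu)<r\le\Delta$, then $\mu\cap W(y,r)$ is nonempty, and any two of its points are joined by a path in $\mu$ with steps shorter than $r$.

{\rm(b)} There are at most $3^d$ critical edges, and their lengths are at most $R(\mu)$.

{\rm(c)} $\displaystyle\int_W|D^2_{x,y}f(\mu)|\,\dint x\le C\int_0^\Delta\big(V_r(\mu)+r^d\I\{R(\mu)\ge r\}\big)\,\dint r$.
\end{lemma}

\begin{proof}
(a) Every point of $W(y,r)$ is at distance less than $r/4$ from $\mu$. Follow the segment from $p\in\mu\cap W(y,r)$ to $y$ in steps of length at most $r/4$, and replace each location by its nearest point of $\mu$. This joins $p$ to the point of $\mu$ nearest to $y$.

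(b) Every edge of $\MST(\mu+y)$ that avoids $y$ belongs to $\MST(\mu)$. So the number of critical edges is the degree of $y$ minus one. The endpoints of a critical edge of length $r$ are joined in $\mu+y$, but not in $\mu$, by a path with steps shorter than $r$. By (a), this is impossible if $r>R(\mu)$.

(c) If $\mu=\emptyset$, the left-hand side is at most $\Delta|W|\le C\Delta^{d+1}$, while $R(\mu)=\Delta$. Otherwise we use \eqref{e:int} and
$$
D^2_{x,y}K_r(\mu)=\#\cC_r(y,\mu)-\#\cC_r(y,\mu+x).
$$
This is at most $3^d$ in absolute value, and it vanishes for $r>R(\mu)$ by (a). If $|x-y|>r$, it vanishes unless $x$ joins two clusters of $\cC_r(y,\mu)$.
\end{proof}

\subsection{A lower bound for the variance}

\begin{lemma}\label{l:var}
For $t\ge t_0$ we have $\BV F\ge ct$.
\end{lemma}

\begin{proof}
Choose $r_0>0$ with $\psi(r_0)\neq0$. Choose $\delta\in(0,r_0/8)$ such that $|\psi-\psi(r_0)|\le|\psi(r_0)|/2$ on $[r_0-2\delta,r_0+2\delta]$. For large $t$, the set $W$ contains at least $ct$ disjoint balls $B_i$ of radius $2r_0$. By independence, $\BV F\ge\sum_i\BV\BE[F\mid\eta\cap B_i]$.

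Fix one of these balls, $B=B(v,2r_0)$, and put $g(\chi):=\BE[F\mid\eta\cap B=\chi]$. Call $\chi\subset B$ \emph{good} if it avoids $B(v,r_0)$ and every point of $\partial B(v,r_0)$ is within distance $\delta$ of $\chi$. The event that $\eta\cap B$ is good has probability at least $c$.

Suppose that $\mu\cap B$ is good, $z\in B(v,\delta)$ and $r\ge\dist(z,\mu)$. The points of $\mu$ within distance $\delta$ of the sphere lie in one $r$-cluster. Every point of $\mu\cap B(z,r)$ is within distance $r+2\delta-r_0\le r$ of one of them. Thus $\#\cC_r(z,\mu)=1$, and so $D_zf(\mu)=\psi(\dist(z,\mu))$. It follows that $|g(\chi+z)-g(\chi)|\ge|\psi(r_0)|/2$ for good $\chi$. With $\chi=\eta\cap B$, the Mecke formula gives
$$
\BV g(\chi)\ge\BE\,\I\{\chi\text{ good}\}\Big((g(\chi)-\BE F)^2+\int_{B(v,\delta)}(g(\chi+z)-\BE F)^2\lambda(\dint z)\Big)\ge c .\qedhere
$$
\end{proof}

\subsection{Empty balls under weighted measures}

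\begin{lemma}\label{l:void}
There is a constant $A_0\ge1$ such that the following holds. Let $w\in\cW_{A_0}$, $s\in[0,1]$, and let $(\eta,\eta')$ be as in \eqref{e:pair}. Then, for every $\kappa>0$,
$$
\BE\big[w(F)e^{\kappa(R(\eta)+R(\eta'))}\big]\le C_\kappa\,\BE w(F),
$$
where $C_\kappa$ does not depend on $t$, $y$, $s$ or $w$.
\end{lemma}

\begin{proof}
Let $z\in W$ and $1\le r\le\Delta$, and put $B_k:=\{x\in W:|x-z|<k\}$. We claim that
\begin{equation}\label{e:void}
\BE[w(F)\I\{\eta'\cap B_r=\emptyset\}]\le Ce^{-cr^d}\,\BE w(F).
\end{equation}
For $k\in\{r,r+1,\dots\}$ let $O_k$ be the event that $\eta$ meets $B_{k+1}\setminus B_k$ or $B_k=W$. Let $E_k$ be the event that $\eta'$ avoids $B_r$ and $\eta$ avoids $B_k\setminus B_r$. If $\eta'\cap B_r=\emptyset$, then $E_k\cap O_k$ occurs for some $k\le\Delta+1$.

On $O_k$, Lemma \ref{l:addone}(b) gives $|F-f(\eta\setminus B_k)|\le M:=C(k^d+\eta(B_k))$. The pair $(E_k,M)$ is independent of $\eta\setminus B_k$, and $\BP(E_k)=e^{-\lambda(B_k)}$. The Cauchy--Schwarz and Jensen inequalities give
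$$
\frac{\BE[w(F)\I_{E_k\cap O_k}]}{\BE w(F)}\le\frac{\BE[e^{M/A_0}\I_{E_k}]}{\BE e^{-M/A_0}}\le\exp\big(-\lambda(B_k)/2+Ck^d/A_0\big).
$$
By \eqref{e:vol}, this is at most $e^{-ck^d}$ if $A_0$ is large. Summing over $k$ proves \eqref{e:void}.

If $2^j<R(\eta')\le2^{j+1}$, then $\eta'$ avoids one of a bounded number of fixed open balls of radius $2^{j-3}$ with centres in $W$. So, under the measure with density $w(F)/\BE w(F)$, the probability of $\{R(\eta')>r\}$ is at most $Ce^{-cr^d}$. The case $s=1$ gives the same bound for $R(\eta)$. Since $d\ge2$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The main estimate}

By Lemma \ref{l:addone}(a) there is a constant $\kappa_0$ such that
\begin{equation}\label{e:k0}
|D_yF|(1+|D_yF|)e^{|D_yF|}\le e^{\kappa_0\dist(y,\eta)}.
\end{equation}
Fix $s\in(0,1)$ and $w\in\cW_{A_0}$, and define
$$
G(\mu):=w(f(\mu))\,e^{\kappa_0\dist(y,\mu)},\qquad Z(\mu):=\BE[G(\eta)\mid\eta'=\mu].
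$$
Thus $Z(\mu)$ is the mean of $G$ at the union of an $s$-thinning of $\mu$ and the independent process $\zeta$. Since $0\le\dist(y,\mu)-\dist(y,\mu+z)\le\dist(z,\mu)$, there is a constant $\kappa$ with
\begin{equation}\label{e:reg}
|\log G(\mu+z)-\log G(\mu)|\le\kappa\dist(z,\mu).
\end{equation}

\begin{proposition}\label{p:main}
Uniformly in $t$, $y$, $s$ and $w$,
$$
\BE\Big[G(\eta)\int|D^2_{x,y}f(\eta')|\,\lambda(\dint x)\Big]\le C\,\BE w(F).
$$
\end{proposition}

We prepare the proof with three lemmas. The first describes how $Z$ changes when a point is inserted. The second bounds the volume $V_r$ by the surface area $U_r$. The third bounds the integral of $U_r$ by a count of critical edges.

\begin{lemma}\label{l:insert}
Let $z\in W\setminus\mu$, and let $p_1,\dots,p_k$, $k\ge1$, be distinct points of $\mu$ such that the path $z,p_1,\dots,p_k$ has steps of length at most $r$.

{\rm(a)} $(1-s)Z(\mu)\le Z(\mu+z)\le2e^{2\kappa r}Z(\mu)$.

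{\rm(b)} If $(1-s)e^{\kappa r}\le1/4$, then
$$
Z(\mu)\le2e^{\kappa r}Z(\mu+z)+\BE\big[G(\eta)\I\{p_1,\dots,p_k\in\zeta'\}\bigm|\eta'=\mu\big].
$$
\end{lemma}

\begin{proof}
Let $\chi_j$ be the union of $\zeta$ and an $s$-thinning of $\mu\setminus\{p_1,\dots,p_j\}$.

(a) For the lower bound, keep only the case in which the thinning removes $z$. For the upper bound, \eqref{e:reg} shows that both $G(\chi_1+p_1+z)$ and $G(\chi_1+z)$ are at most $e^{2\kappa r}G(\chi_1+p_1)$. Hence
$$
Z(\mu+z)\le2se^{2\kappa r}\BE G(\chi_1+p_1)+(1-s)^2\BE G(\chi_1)\le2e^{2\kappa r}Z(\mu).
$$

(b) The event that $p_j$ is the first of the points $p_1,\dots,p_k$ to survive the thinning contributes $(1-s)^{j-1}s\,\BE G(\chi_j+p_j)$ to $Z(\mu)$. Inserting $p_{j-1},\dots,p_1,z$ in this order and using \eqref{e:reg}, we get
$$
Z(\mu+z)\ge s^{j+1}e^{-\kappa rj}\,\BE G(\chi_j+p_j).
$$
As $s\ge3/4$, the contribution is at most $\frac43\,3^{1-j}e^{\kappa r}Z(\mu+z)$. Sum over $j$. On the remaining event, all of $p_1,\dots,p_k$ belong to $\zeta'$.
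\end{proof}

We shall use the relative isoperimetric inequality. If $K$ is a convex body and $\Sigma$ is closed, then
\begin{equation}\label{e:iso}
|K\cap\Sigma|\,|K\setminus\Sigma|\le C\diam(K)\,|K|\,\cH^{d-1}(\partial\Sigma\cap\interior K).
\end{equation}
This is the $L^1$ Poincar\'e inequality for convex domains \cite{AD}, applied to an indicator function. It gives nothing where $\Sigma=Q^r\cap Q'^r$ fills almost all of $K$, which can happen when the two clusters are interlaced. We control that situation by removing one point.

\begin{lemma}\label{l:slot}
Let $\kappa_1:=2\kappa+d+1$. For $0<r\le\Delta$, with all functionals evaluated at $\eta'$,
$$
\BE[ZV_r]\le Ce^{\kappa_1r}\,\BE[ZU_r]+Cr^d\,\BE[Z\I\{R\ge r\}].
$$
\end{lemma}

\begin{proof}
Let $0<\delta\le3^{-d}/2$. Say that $z\in W$ is \emph{covered} by a cluster $Q'$ if
$$
|W(z,r)\setminus Q'^r|\le\delta|W(z,r)|.
$$

{\it Step 1.} Let $Q,Q'\in\cC_r(y,\mu)$ be distinct and put $\Sigma:=Q^r\cap Q'^r$. Let $Q_0$ be a maximal subset of $Q$ with mutual distances larger than $r$. The sets $W(p,2r)$, $p\in Q_0$, cover $\Sigma$ and overlap at most $5^d$ times. If $p$ is not covered by $Q'$, then $|W(p,2r)\setminus\Sigma|\ge2^{-d}\delta|W(p,2r)|$ by \eqref{e:vol}. In that case \eqref{e:iso} gives
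$$
|\Sigma\cap W(p,2r)|\le C\delta^{-1}r\,\cH^{d-1}(\partial\Sigma\cap\interior W(p,2r)).
$$
For covered $p$ we bound this volume by $Cr^d$. At a point of $\partial\Sigma\cap\interior W$, the distance to $Q$ or to $Q'$ equals $r$. At most $3^d$ points of $Q_0$ lie in $B(y,r)$, and the existence of two clusters forces $R\ge r$ by Lemma \ref{l:det}(a). Summing over the pairs $(Q,Q')$, we find that
\begin{equation}\label{e:V}
V_r\le C\delta^{-1}r\,U_r+Cr^d\big(\I\{R\ge r\}+M_r\big).
\end{equation}
Here $M_r$ counts the pairs $(p,Q')$ such that $Q'\in\cC_r(y,\mu)$, the point $p\notin B(y,r)$ belongs to another cluster of $\cC_r(y,\mu)$, and $p$ is covered by $Q'$.

{\it Step 2.} For distinct $Q,Q'\in\cC_r(y,\mu)$, let $J(Q,Q')$ be the set of $z\in Q^r\setminus Q'^r$ that are covered by $Q'$. We claim that
\begin{equation}\label{e:J}
|J(Q,Q')|\le C\delta\,|Q^r\cap Q'^r|.
\end{equation}
Let $\{z_i\}$ be a maximal subset of $J(Q,Q')$ with mutual distances larger than $r$. The sets $W(z_i,r)$ cover $J(Q,Q')$, overlap at most $3^d$ times, and satisfy
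$$
|J(Q,Q')\cap W(z_i,r)|\le\delta|W(z_i,r)|.
$$
Let $v$ be the midpoint of $z_i$ and a point of $Q\cap B(z_i,r)$. Then $W(v,r/2)\subset Q^r\cap W(z_i,r)$ and $W(z_i,r)\subset W(v,3r/2)$. By \eqref{e:vol}, $Q^r$ occupies at least the fraction $3^{-d}$ of $W(z_i,r)$. Since $z_i$ is covered, $Q^r\cap Q'^r$ occupies at least the fraction $3^{-d}/2$. This proves \eqref{e:J}.

{\it Step 3.} Let $(p,Q')$ be counted by $M_r(\mu)$, and remove $p$ from $\mu$. The cluster of $p$ may split. Since $p\notin B(y,r)$, one of its pieces $Q$ meets $B(y,r)$, and $p\in Q^r$. The cluster $Q'$ is unchanged. Thus $p$ belongs to the set $J(Q,Q')$ of the configuration $\mu\setminus\{p\}$. The Mecke formula, Lemma \ref{l:insert}(a) and \eqref{e:J} give
$$
\BE[ZM_r]\le C\,\BE\sum_{(Q,Q')}\int_{J(Q,Q')}Z(\eta'+z)\,\dint z\le C\delta e^{2\kappa r}\,\BE[ZV_r].
$$
Now take $\delta=ce^{-(2\kappa+d)r}$ with $c$ small. Then the term $M_r$ in \eqref{e:V} contributes at most $\frac12\BE[ZV_r]$. This quantity is finite, because $V_r\le9^d|W|$, and can be moved to the left-hand side.
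\end{proof}

\begin{lemma}\label{l:surface}
With all functionals evaluated at $\eta'$,
$$
\BE\Big[Z\int_0^\Delta e^{\kappa_1r}U_r\,\dint r\Big]\le C\,\BE[Ze^{CR}].
$$
\end{lemma}

\begin{proof}
Let $z\in W$, $p\in\mu$ and $r:=|z-p|$. Call $(z,p)$ a \emph{gap} of $\mu$ if there are distinct $Q,Q'\in\cC_r(y,\mu)$ with $p\in Q$, $\dist(z,Q)=r$ and $z\in Q'^r$. Polar coordinates around each point $p$ give
\begin{equation}\label{e:polar}
\int_0^\Delta e^{\kappa_1r}U_r(\mu)\,\dint r\le3^d\int_W\ \sum_{p:\,(z,p)\text{ gap}}e^{\kappa_1|z-p|}\,\dint z .
\end{equation}
For $\mu=\eta'$, all distances in $\mu+y+z$ are distinct, almost surely and for almost all $z$. If $(z,p)$ is a gap, then $\{z,p\}$ is the shortest edge leaving $Q$ in $\mu+z$, so it belongs to $\MST(\mu+z)$. Its endpoints are joined by shorter edges through $Q'$, $y$ and $Q$. Hence $\{z,p\}$ is a critical edge of $\mu+z$. In particular, each $z$ belongs to at most $3^d$ gaps.

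Let $b_r:=|B(0,r)|$. Choose constants $\kappa_2\ge\kappa$ and $c_2>0$ such that
$$
c_2e^{-\kappa_2r}\max\{e^{\kappa r},\,b_r/a,\,e^{\kappa_1r}b_r^2\}\le1/4,\qquad r\ge0 .
$$
Call $r\ge0$ \emph{small} if $1-s\le c_2e^{-\kappa_2r}$. If there are small values, let $r_s$ be the largest one. Let $Y$ be the set of $z\in W$ that are joined to $y$ by a path with steps at most $r_s$ whose inner vertices, at least one in number, are distinct points of $\zeta'$. If there are no small values, put $r_s:=0$ and $Y:=\emptyset$. Counting paths gives
\begin{equation}\label{e:Y}
e^{\kappa_1r_s}\,\BE|Y|\le C .
\end{equation}
Indeed, when small values exist, $\BE|Y|\le b_{r_s}\sum_{k\ge1}((1-s)b_{r_s}/a)^k\le C(1-s)b_{r_s}^2$.

Let $(z,p)$ be a gap of $\mu$ and $r=|z-p|$. There is a path in $Q$ from $p$ to $B(y,r)$ with steps at most $r$. We use Lemma \ref{l:insert}(b) along this path if $r$ is small, and the lower bound in Lemma \ref{l:insert}(a) otherwise. In both cases,
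$$
e^{\kappa_1r}Z(\mu)\le Ce^{(\kappa_1+\kappa_2)r}Z(\mu+z)+e^{\kappa_1r_s}\,\BE[G(\eta)\I\{z\in Y\}\mid\eta'=\mu].
$$
Insert this into \eqref{e:polar} and take expectations. Since $\zeta'$ is independent of $\eta$, \eqref{e:Y} shows that the second summand contributes at most $C\,\BE G(\eta)=C\,\BE Z$. By the Mecke formula, the first contributes at most
$$
C\,\BE\Big[Z(\eta')\sum_{e\text{ critical in }\eta'}e^{(\kappa_1+\kappa_2)|e|}\Big].
$$
Lemma \ref{l:det}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
Condition on $\eta'$ and apply Lemmas \ref{l:det}(c), \ref{l:slot} and \ref{l:surface}. The left-hand side is then at most
$$
C\,\BE[Z(\eta')e^{CR(\eta')}]\le C\,\BE\big[w(F)e^{\kappa_0R(\eta)+CR(\eta')}\big],
$$
and Lemma \ref{l:void} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euclid}]
Since $|F|\le\Delta\,\eta(W)$, all exponential moments of $F$ are finite. Lemmas \ref{l:addone}(a) and \ref{l:void} give $\BE\int(D_xF)^2\lambda(\dint x)\le Ct$. With the Poincar\'e inequality and Lemma \ref{l:var}, this proves the variance bounds. By Lemma \ref{l:addone}(a) and \eqref{e:vol},
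$$
|\BE D_xf(\mu\cup\zeta)|\le C\,\BE\dist(x,\zeta)\le C\int_0^\infty e^{-c(1-s)r^d}\dint r\le C(1-s)^{-1/d}.
$$
As $d\ge2$, \eqref{e:b} holds with $\gamma\le C$.

Let $A\ge A_0$ and $w\in\cW_A$. By \eqref{e:k0}, Lemma \ref{l:void} and Proposition \ref{p:main}, each $y$ contributes at most $C\,\BE w(F)$ to the integral defining $\BE[w(F)\Gamma_A]$. Thus $\BE[w(F)\Gamma_A]\le Ct\,\BE w(F)$, with $C$ independent of $A$. Since $\sigma^2\ge ct$, condition \eqref{e:H} holds when $A$ is a sufficiently large constant.
\end{proof}

\section{Minimal spanning trees of weighted graphs}\label{s:graph}

In this section constants depend only on the degree bound $D$. Let $E$ be the edge set. Let $\eta$ be a Poisson process on $E\times[0,1)$ whose intensity measure $\lambda$ is the product of counting measure and
$$
\nu(\dint r):=\dint r/(1-r).
$$
We call $r$ the \emph{time} of the point $(e,r)$. The first time on an edge is uniform on $[0,1]$, and we take it as the weight of that edge.

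The \emph{$r$-clusters} are the components formed by the edges that carry a point of time at most $r$. Let $K_r$ be their number, so that $F=f(\eta)=\int_0^1(K_r-1)\,\dint r$. Let $T_e$ be the time at which the endpoints of $e$ become connected. Write $e\sim_ve'$ if $e$ and $e'$ join the same pair of distinct $v$-clusters. Then
\begin{equation}\label{e:gD}
D_{(e,r)}F=-(T_e-r)_+,\qquad D^2_{(e,r),(e',u)}F=\int_{r\vee u}^1\I\{e\sim_ve'\}\,\dint v .
\end{equation}
In particular $|D_{(e,r)}F|\le1-r$.

\subsection{Calculus under the tilted measure}

Fix $|\theta|\le\theta_0$, where $\theta_0\le1/2$ is a small constant. Let $\BP^\theta$ have density $e^{\theta F}/\BE e^{\theta F}$. For a bounded functional $U$ and a finite configuration $\mu$ on $E\times[0,r]$, put
$$
\BE_r[U](\mu):=\frac{\BE[e^{\theta f(\mu+\eta_{>r})}U(\mu+\eta_{>r})]}{\BE[e^{\theta f(\mu+\eta_{>r})}]},
$$
where $\eta_{>r}$ is the part of $\eta$ after time $r$. This is the conditional expectation under $\BP^\theta$ given that the past is $\mu$. Let $\BC_r$ be the corresponding covariance. For $x=(e,r)$ define
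$$
\nabla_xU:=\BE_r[U](\mu+\delta_x)-\BE_r[U](\mu),\qquad a_x:=e^{\theta D_xF},\qquad k_x:=\BE_r[a_x].
$$
Both $a_x$ and $k_x$ lie in $[1/2,2]$ and equal $1+O(\theta)$. Directly from the definitions,
\begin{equation}\label{e:grad}
k_x\nabla_xU=\BE_r[a_xD_xU]+\BC_r(a_x,U).
\end{equation}
At a point $z$, the density process of $\BP^\theta$ is multiplied by $k_z$. So, under $\BP^\theta$, $\eta$ has stochastic intensity $k_z$ with respect to $\lambda$. Bounded martingales of a point process are integrals against its compensated measure (see \cite{LB}), and the martingale $\BE_u[U]$ jumps by $\nabla_zU$ at $z$. Therefore
\begin{equation}\label{e:cov2}
\BC_r(U,V)=\BE_r\int_{E\times(r,1)}k_z\nabla_zU\,\nabla_zV\,\lambda(\dint z),
\end{equation}
where the integrand is evaluated at the past of $z$.

The counting argument is short in this model. Uniformly in the past and in $e,r,u$,
\begin{equation}\label{e:bare}
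\sum_{e'\in E}\BE_u|D^2_{(e,r),(e',u)}F|\le2(1-u).
\end{equation}
Indeed, by \eqref{e:gD} the left-hand side is at most $(1-u)\sum_{e'}\BE_u\int_u^1\I\{e\sim_ve'\}\,\nu(\dint v)$. If $e\sim_ve'$, then inserting the point $(e',v)$ makes $T_e=v$. The insertion changes the density by a factor of at least $1/2$, and almost surely at most one point of $\eta_{>u}$ has time $T_e$. So \eqref{e:bare} follows from the Mecke formula.

\begin{lemma}\label{l:prop}
If $\theta_0$ is small enough, the following holds for bounded $U$. Hypotheses and conclusions are understood for all configurations and all $x=(e,r)$.

{\rm(a)} If $|D_xU|\le(1-r)w(F)$ with $w\in\cW_1$, then
$$
|\nabla_xU|\le C(1-r)\BE_rw(F),\qquad|\nabla_xU-\BE_r[D_xU]|\le C|\theta|(1-r)\BE_rw(F).
$$

{\rm(b)} If $\sum_e\BE_r|D_{(e,r)}U|\le\beta$, then $\sum_e|\nabla_{(e,r)}U|\le C\beta$.
\end{lemma}

\begin{proof}
The case $\theta=0$ is immediate, so let $\theta\ne0$. For $x=(e,u)$ and $z=(e',u)$ put
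$$
c_u(e,e'):=k_z\nabla_za_x=\BE_u\big[e^{\theta(f(\eta+\delta_x+\delta_z)-F)}\big]-k_xk_z .
$$
This is symmetric in $e$ and $e'$. Let $\varrho(u)$ be the supremum of $\sum_{e'}|c_u(e,e')|$ over all pasts and all $e$. The trivial bound is $\varrho(u)\le Cm|\theta|(1-u)$.

Let $r<u$ and $z=(e',u)$. If $T_e\le u$, then $\nabla_za_{(e,r)}=0$. Otherwise $D_{(e,r)}F=D_{(e,u)}F-(u-r)$, with or without $z$. In both cases $|k_z\nabla_za_{(e,r)}|\le2|c_u(e,e')|$. So \eqref{e:grad} and \eqref{e:cov2} give, for $x=(e,r)$,
\begin{equation}\label{e:duh}
|k_x\nabla_xU-\BE_r[a_xD_xU]|\le2\,\BE_r\int_r^1\sum_{e'}|c_u(e,e')|\,|\nabla_{(e',u)}U|\,\nu(\dint u).
\end{equation}
Take $U=a_{(e'',r)}$ and sum over $e$. The symmetry of $c_u$ and \eqref{e:bare} yield
$$
\varrho(r)\le C_1|\theta|(1-r)+C_1I(r),\qquad I(r):=\int_r^1\varrho(u)^2\,\nu(\dint u).
$$
By the trivial bound, $I(r)\le|\theta|(1-r)$ for $r$ close to $1$. Suppose that this inequality holds on $[r,1)$. Then $\varrho(u)\le2C_1|\theta|(1-u)$ on that interval, so
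$$
I(r)\le2C_1^2\theta^2(1-r)^2\le|\theta|(1-r)/2,
$$
provided $\theta_0\le1/(4C_1^2)$. By continuity of $I$, the inequality holds on all of $[0,1)$. We conclude that
\begin{equation}\label{e:rho}
\int_r^1\varrho(u)\,\nu(\dint u)\le C|\theta|(1-r).
\end{equation}

(a) The supremum $M$ of $|\nabla_xU|/\BE_rw(F)$ is finite, since $U$ and $F$ are bounded. By \eqref{e:rho}, the right-hand side of \eqref{e:duh} is at most $C|\theta|M(1-r)\BE_rw(F)$. Hence $M\le C+C|\theta|M$, and so $M\le C$ for small $\theta_0$. Both claims now follow from \eqref{e:duh}.

(b) Let $M<\infty$ be the supremum of $\sum_e|\nabla_{(e,r)}U|$. Summing \eqref{e:duh} over $e$ and using symmetry and \eqref{e:rho}, we get $M\le C\beta+C|\theta|M$.
\end{proof}

\begin{proposition}\label{p:tilt}
If $\theta_0$ is small enough, the variance $\sigma_\theta^2$ of $F$ under $\BP^\theta$ satisfies $cm\le\sigma_\theta^2\le Cm$. Moreover, if $w_1,w_2\in\cW_1$, $|\varphi'|\le w_1$ and $|\varphi''|\le w_2$, then
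\begin{equation}\label{e:tilt}
|\BC^\theta(F,\varphi(F))-\sigma_\theta^2\,\BE^\theta\varphi'(F)|\le Cm\big(|\theta|\,\BE^\theta w_1(F)+\BE^\theta w_2(F)\big).
\end{equation}
\end{proposition}

\begin{proof}
For $x=(e,r)$ let $g_x:=\BE_r[D_xF]$, evaluated at the part of $\eta$ up to time $r$, and let $H_x:=g_xD_xF$. Lemma \ref{l:prop}(a) and Taylor's formula give
\begin{align*}
\nabla_xF&=g_x+O(|\theta|(1-r)),\\
\nabla_x\varphi(F)&=\BE_r[\varphi'(F)D_xF]+O\big((1-r)\BE_r[|\theta|w_1(F)+w_2(F)]\big).
\end{align*}
Since $\int(1-r)\,\lambda(\dint x)=m$, formula \eqref{e:cov2} shows that
\begin{equation}\label{e:t1}
\BC^\theta(F,\varphi(F))=\int\BE^\theta[\varphi'(F)H_x]\,\lambda(\dint x)+O\big(m\,\BE^\theta[|\theta|w_1(F)+w_2(F)]\big).
\end{equation}

Let $z=(e',u)$. We have
$$
D_zH_x=g_xD^2_{x,z}F+(D_zg_x)\,D_xf(\eta+\delta_z).
$$
If $u>r$, then $D_zg_x=0$. If $u\le r$, then $D_zg_x=\nabla_{(e',r)}D_xF$, because $g_x$ depends on the past only through the partition into $r$-clusters. By \eqref{e:bare} and Lemma \ref{l:prop}(b), $\sum_{e'}|\nabla_{(e',r)}D_xF|\le C$. Hence $\sum_{e'}\BE_u|D_zH_x|\le C(1-r)$. Applying Lemma \ref{l:prop}(b) again, we get $\sum_{e'}|\nabla_zH_x|\le C(1-r)$.

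On the other hand, $|\nabla_z\varphi'(F)|\le C(1-u)\BE_uw_2(F)$ by Lemma \ref{l:prop}(a). Now \eqref{e:cov2} yields
$$
|\BC^\theta(\varphi'(F),H_x)|\le C(1-r)\,\BE^\theta w_2(F).
$$
Together with \eqref{e:t1}, this proves \eqref{e:tilt} with $v:=\int\BE^\theta g_x^2\,\lambda(\dint x)$ in place of $\sigma_\theta^2$. Taking for $\varphi$ the identity gives $\sigma_\theta^2=v+O(m|\theta|)$, and \eqref{e:tilt} follows.

Clearly $v\le m$. Under $\BP^\theta$ the stochastic intensity is at most $2$. So, with probability at least $4^{-D}$, no edge at a given endpoint of $e$ carries a point up to time $1/2$. Thus $|\BE^\theta g_{(e,r)}|=\BE^\theta(T_e-r)_+\ge4^{-D-1}$ for $r\le1/4$, and $v\ge cm$. The bounds on $\sigma_\theta^2$ follow if $\theta_0$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{t:graph}}

We treat the upper tail; the lower tail is obtained in the same way with $\theta<0$. Since $\Lambda''(\theta)=\sigma_\theta^2$ lies between $cm$ and $Cm$, for $0<x\le c\sqrt m$ there is $\theta\in(0,\theta_0]$ with $\Lambda'(\theta)=x\sigma$, and $\theta\le Cx/\sqrt m$. Put $Y:=(F-\BE^\theta F)/\sigma_\theta$ and $y:=\theta\sigma_\theta$. Then
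$$
\BP(F-\BE F>x\sigma)=e^{-\Lambda^*(x\sigma)}\,\BE^\theta[e^{-yY}\I\{Y>0\}].
$$
By Proposition \ref{p:tilt}, $Y$ satisfies the assumption of Lemma \ref{l:interval} under $\BP^\theta$, with $\delta=C\theta$ and $\eps=C/\sqrt m$. Writing $\Psi(y):=e^{y^2/2}\oP(y)$, we obtain
\begin{equation}\label{e:last}
\BP(F-\BE F>x\sigma)=e^{-\Lambda^*(x\sigma)}\,\Psi(y)\big(1+O((1+x)/\sqrt m)\big).
\end{equation}

It remains to compare $y$ with $x$. Apply \eqref{e:tilt} under $\BP$ to $\varphi(v)=e^{\theta v}$, and under $\BP^\theta$ to $\varphi(v)=e^{-\theta v}$. This gives
$$
\Lambda'(\theta)=\theta\sigma^2+O(m\theta^2),\qquad\Lambda'(\theta)=\theta\sigma_\theta^2+O(m\theta^2).
$$
Hence $y=x(1+O(\theta))$. Since $\Psi(y)$ is decreasing and $y\Psi(y)$ is increasing, $\Psi(y)=\Psi(x)(1+O(\theta))$. With \eqref{e:last}, this proves the main formula.

Finally, the first of the two expansions of $\Lambda'$ shows that $(\Lambda^*)'(u)=u/\sigma^2+O(u^2/m^2)$ for $0\le u\le x\sigma$. Integration gives $\Lambda^*(x\sigma)=x^2/2+O(x^3/\sqrt m)$. \qed

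\end{document}
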